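\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mb}{\mathbf}
\newcommand{\bs}{\boldsymbol}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\sbp}{\mathfrak{p}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}[1]{\langle#1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\title{Bulk Universality from Weak to Strong Non-Hermiticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A=W_1+i\sqrt{\tau_N}W_2$, where $W_1$ and $W_2$ are independent complex Wigner matrices whose entries have finite moments. We prove that the bulk correlation functions of $A$ are universal in the whole range $N^{-1}\lesssim\tau_N\le1$. The limit is given by the kernel of Fyodorov, Khoruzhenko and Sommers when $N\tau_N$ has a finite positive limit, and by the Ginibre kernel when $N\tau_N\to\infty$, however slowly. We assume neither smoothness nor matching of higher moments, so Bernoulli entries are allowed. When $W_1$ and $W_2$ are real symmetric and $\tau_N\le N^{-\omega}$ for some $\omega>0$, we also prove that the local statistics of the complex symmetric matrix $A$ agree asymptotically with those of its Gaussian counterpart.
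\end{abstract}

\section{Introduction}
When a chaotic quantum system is opened to its environment, its energy levels become complex resonances. A random matrix model for them should have an anti-Hermitian part of adjustable size. The Gaussian model of this type is the elliptic ensemble
\begin{equation}\label{eq:B}
B=V_1+i\sqrt{\tau}\,V_2,\qquad \tau=\tau_N\in[0,1],
\end{equation}
with $V_1,V_2$ independent GUE matrices. If $N\tau\to\infty$, its eigenvalues fill the ellipse $\{\mc E\le1\}$, where
\[
\mc E(x+iy)=\frac{1+\tau}{4}\Big(x^2+\frac{y^2}{\tau^2}\Big),
\]
and locally they form the determinantal process with the Ginibre kernel
\[
K_\infty(z,w)=\pi^{-1}e^{z\bar w-|z|^2/2-|w|^2/2}.
\]
The passage to Hermitian statistics takes place at $\tau\asymp N^{-1}$. In this regime of weak non-Hermiticity, Fyodorov, Khoruzhenko and Sommers \cite{FKS1} found the kernels
\[
K_\alpha(z,w)=\frac{e^{-[(\Im z)^2+(\Im w)^2]/4\alpha}}{(2\pi)^{3/2}\alpha^{1/2}}\int_{-1}^1e^{-2\alpha\lambda^2+i\lambda(z-\bar w)}d\lambda,\qquad0<\alpha<\infty,
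\]
and they argued heuristically that these are universal \cite{FKS2}. Akemann, Cikovic and Venker \cite{ACV} proved this for Gaussian ensembles with a trace constraint. Osman \cite{O} proved it when $V_1,V_2$ are replaced by Wigner matrices whose entries have a sub-Gaussian density with sufficiently many derivatives. The smoothness is needed there for the reverse heat flow.

At the other end of the range, bulk universality for complex i.i.d.\ matrices is due to Maltsev and Osman \cite{MO}, following the four moment theorem of Tao and Vu \cite{TV15}. Deformed Ginibre matrices are treated in \cite{ASS,Z}. For fixed $\tau$ the elliptic law \cite{NO} and its local version \cite{AK} are known. We know of no earlier universality result for pairs of Wigner matrices with discrete entries in the weak regime, or for non-Gaussian pairs with $N^{-1}\ll\tau\ll1$.

In this paper we remove the smoothness assumption of \cite{O} and cover the whole range of $\tau$. The main idea is that for $\tau\le N^{-\omega}$ the problem reduces to a Hermitian one. We first replace $W_2$ by a Gaussian matrix, after which $W_1$ enters only through its eigenvalues. These can be coupled to Gaussian eigenvalues by Dyson Brownian motion \cite{BEYY,Bou}, and we show that the coupling carries over to the complex spectrum. This argument uses no formula for the correlation functions, so it also applies to complex symmetric matrices. For $\tau>N^{-\omega}$ we follow the method of \cite{MO}, with estimates that depend polynomially on $\tau$. Both parts rest on a resolvent bound and a comparison argument that are uniform in $\tau\in[0,1]$.

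\paragraph{Notation}
We write $\Tr{X}=N^{-1}\tr X$ and $|X|=\sqrt{X^*X}$. The operator norm, Hilbert--Schmidt norm and least singular value are $\|X\|$, $\|X\|_{HS}$ and $s_{\min}(X)$. A bold letter denotes a vector or the corresponding diagonal matrix, $\mb e_j$ are the coordinate vectors, $\Delta(\mb z)$ is the Vandermonde determinant, and $\sigma_X=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The semicircle density on $[-2,2]$ is $\rho_{sc}$ and its $N$-quantiles are $\gamma_j$. An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le N^{c}Y$ w.o.p.\ for every $c>0$.

An \emph{atom distribution} is a law on $\R$ with mean zero, variance one and finite moments. A Wigner matrix of class $\beta\in\{1,2\}$ with atom distribution $\nu$ is $W=N^{-1/2}\sum_ex_eT_e$, where the \emph{coordinates} $x_e$ are independent with law $\nu$ and $T_e$ runs through
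\[
\sqrt{2/\beta}\,\mb e_j\mb e_j^*,\qquad\beta^{-1/2}(\mb e_j\mb e_l^*+\mb e_l\mb e_j^*),\qquad\text{and, if }\beta=2,\quad2^{-1/2}i(\mb e_j\mb e_l^*-\mb e_l\mb e_j^*)\qquad(j<l).
\]
Gaussian $\nu$ gives the GOE or GUE. We fix two atom distributions $\nu_1,\nu_2$, take independent Wigner matrices $W_1,W_2$ of class $\beta$ with these distributions, and set
\begin{equation}\label{eq:A}
A=W_1+i\sqrt\tau\,W_2 .
\end{equation}
We let $B$ be the Gaussian matrix \eqref{eq:B} of the same class.

Given a centre $z_0$ and a scale $r$, both of which may depend on $N$, and fixed real functions $f_1,\dots,f_n\in C_c^\infty(\C)$, put
\[
L_f(A)=\sum_{j}f\Big(\frac{z_j-z_0}{r}\Big),\qquad\mb L=(L_{f_1},\dots,L_{f_n}),
\]
where $z_1,\dots,z_N$ are the eigenvalues of $A$. Fix an integer $m\ge0$ and let $\Omega(\mb x)=(1+|\mb x|^2)^m$. Let $\Phi\in C^\infty(\R^n)$ be such that $\Phi$ and its derivatives up to order six are $O(\Omega^{1/2})$.

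\begin{theorem}\label{thm1}
Let $\beta\in\{1,2\}$ and $\omega,\kappa>0$. Assume that
\[
0\le\tau\le N^{-\omega},\quad N^{-2}\le r\le N^{-\omega},\quad|\Re z_0|\le2-\kappa,\quad|\Im z_0|\le N^{-\omega}.
\]
Then, with $C$ independent of $N,\tau,r$ and $z_0$,
\[
\big|\E\Phi(\mb L(A))-\E\Phi(\mb L(B))\big|\le\frac{C}{\sqrt{\log N}}\,\E\Omega(\mb L(B)).
\]
\end{theorem}

For $m=0$ this compares the laws of the two point processes. Our main result identifies the limit in the complex case, with no upper restriction on $\tau$.

\begin{theorem}\label{thm2}
Let $\beta=2$ and $\tau\in(0,1]$. Assume one of the following.
\begin{itemize}
\item[(i)] $E\in(-2,2)$ and $N\tau(\pi\rho_{sc}(E))^2\to\alpha\in(0,\infty)$. Set $z_0=E$ and $r=(N\pi\rho_{sc}(E))^{-1}$.
\item[(ii)] $N\tau\to\infty$ and $\mc E(z_0)\le1-\kappa$ for a fixed $\kappa>0$. Set $\alpha=\infty$ and $r^2=4\tau/(N(1+\tau))$.
\end{itemize}
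Then for every $k\in\mathbb N$ and $f\in C_c(\C^k)$,
\[
\lim_{N\to\infty}\E\sum_{j_1,\dots,j_k\ \mathrm{distinct}}f\Big(\frac{z_{j_1}-z_0}{r},\dots,\frac{z_{j_k}-z_0}{r}\Big)=\int_{\C^k}f(\mb w)\det[K_\alpha(w_j,w_l)]\,d\mb w .
\]
\end{theorem}

Case (i) is Theorem 2 of \cite{O} for arbitrary atom distributions. The parameter is printed there with the first power of $\pi\rho_{sc}(E)$; Lemma \ref{lem:gauss} below shows that it should be the square. The pointwise statement for Gauss-divisible matrices in Theorem 1 of \cite{O} is neither used nor superseded. We do not treat real non-symmetric matrices, the points $\pm2$, or $\beta=1$ outside the range of Theorem \ref{thm1}.

\section{Preliminaries}
We collect the results that we quote. The first can be found in \cite{EYY,EKYY}.

\begin{lemma}\label{lem:wigner}
Let $x_e$ be independent real centred variables of variance one, each of whose moments is bounded uniformly in $e$ and $N$. For deterministic $M$ we have
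\begin{equation}\label{eq:LDE}
\sum_{e,e'}(x_ex_{e'}-\delta_{ee'})M_{ee'}\prec\|M\|_{HS}.
\end{equation}
The ordered eigenvalues of $W=N^{-1/2}\sum x_eT_e$ satisfy $\lambda_j-\gamma_j\prec N^{-2/3}\min(j,N+1-j)^{-1/3}$. In particular $\|W\|\le3$ w.o.p.\ and
\begin{equation}\label{eq:rigid}
\Tr{\varphi(W)}-\int\varphi\rho_{sc}\prec N^{-1}\|\varphi'\|_\infty.
\end{equation}
If $|w|\le10$ and $\Im w\ge N^{-1/2}$, the entries of $(W-w)^{-1}$ are bounded by $2$ w.o.p.
\end{lemma}

The eigenvalues of the Ornstein--Uhlenbeck process $W(s)\overset d=e^{-s/2}W(0)+\sqrt{1-e^{-s}}\,V_1$ follow the Dyson Brownian motion
\begin{equation}\label{eq:DBM}
d\lambda_j=\sqrt{\frac2{\beta N}}\,db_j+\Big(\frac1N\sum_{l\ne j}\frac1{\lambda_j-\lambda_l}-\frac{\lambda_j}2\Big)ds .
\end{equation}
Put $E^s=E\cosh(s/2)+i\sqrt{4-E^2}\sinh(s/2)$. The following coupling was introduced in \cite{BEYY}. The estimates are Bourgade's \cite[Theorems 2.8 and 3.1]{Bou}. The second is stated, with a weaker error, in the form given in \cite[Section 2.2]{LS}.

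\begin{lemma}\label{lem:coupling}
Let $\bs\lambda(s),\bs\mu(s)$ solve \eqref{eq:DBM} with the same Brownian motions. Let $\bs\lambda(0)$ be the spectrum of a Wigner matrix with uniformly sub-Gaussian atom distribution, and $\bs\mu(0)$ that of an independent Gaussian one. Let $|E|\le2-\kappa$ and $t=N^{-c}$ with $0<c<1/2$. Then $\max_j|\lambda_j(t)-\mu_j(t)|\prec(Nt)^{-1}$, and for $|\gamma_j|\le2-\kappa/2$,
\[
\lambda_j(t)-\mu_j(t)=\frac{\zeta(\bs\lambda(0))-\zeta(\bs\mu(0))}N+O_\prec\Big(\frac{1+N|\gamma_j-E|}{N^2t^2}\Big),\qquad\zeta(\mb x)=c_*\sum_l\Im\log(x_l-E^t).
\]
Here $c_*\asymp1$ depends only on $E$ and $t$.
\end{lemma}

For a random variable $\chi$ with independent copies $\chi_j$, define the small ball probability
\[
\sbp(\mb v,\delta)=\sup_{a\in\C}\Pb\Big(\Big|\sum_j\chi_jv_j-a\Big|\le\delta\Big).
\]
We need the inverse Littlewood--Offord theorem of Tao and Vu \cite[Theorem 3.2]{TV08}.

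\begin{lemma}\label{lem:ILO}
Let $\chi$ have finite non-zero variance and either be real or have i.i.d.\ real and imaginary parts. Let $0<c\le1$, let $n$ be large, and let $\delta\ge\exp(-n^{c/2})$ and $p=n^{-O(1)}$. The unit vectors $\mb v\in\C^n$ with $\sbp(\mb v,\delta)\ge p$ can be covered by $n^{(-1/2+c)n}p^{-n}+e^{o(n)}$ balls of radius $\delta$ in $\ell^\infty$.
\end{lemma}

We also use the Carbery--Wright inequality \cite{CW}: a non-zero complex polynomial $S$ of degree at most two in real Gaussian variables satisfies
\begin{equation}\label{eq:CW}
\Pb\big(|S|^2\le x\,\E|S|^2\big)\le Cx^{1/4}.
\end{equation}

The last lemma combines the partial Schur decomposition with the duality formula for characteristic polynomials; see \cite{MO}, and also \cite{G}. A Ginibre matrix has i.i.d.\ complex Gaussian entries of variance $1/N$.

\begin{lemma}\label{lem:schur}
Let $X_0=X$ be deterministic and $G$ an $N\times N$ Ginibre matrix. Given unit vectors $\mb v_j\in\C^{N-j+1}$, let $X_j$ be the compression of $X_{j-1}$ to $\mb v_j^\perp$. The $k$-point function of $X+\sqrt tG$ is
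\begin{equation}\label{eq:rho}
\rho^{(k)}(\mb w)=|\Delta(\mb w)|^2\int\Psi(\mb w;X_k)\prod_{j=1}^k\Big(\frac N{\pi t}\Big)^{N-j+1}e^{-\frac Nt\|(X_{j-1}-w_j)\mb v_j\|^2}\frac{dS(\mb v_j)}{2\pi},
\end{equation}
where $dS$ is surface measure and $\Psi(\mb w;Y)=\E\prod_j|\det(Y+\sqrt tG'-w_j)|^2$ for a Ginibre matrix $G'$ of size $N-k$. Moreover,
\begin{equation}\label{eq:dual}
\Psi(\mb w;Y)=\Big(\frac N{\pi t}\Big)^{k^2}\int_{\C^{k\times k}}e^{-\frac Nt\tr QQ^*}\det\begin{pmatrix}Q&\mb w-Y\\Y^*-\bar{\mb w}&Q^*\end{pmatrix}dQ ,
\end{equation}
where $Q$ and $\mb w$ act on the first factor of $\C^k\otimes\C^{N-k}$ and $Y$ on the second.
\end{lemma}

\section{Properties of $\mc A_N$}
Write \eqref{eq:A} as $A=N^{-1/2}\sum_ex_eT_e$, where $e$ now runs over the coordinates of both matrices and the factor $i\sqrt\tau$ is included in $T_e$. Let $\mc A_N$ be the class of all such matrices whose coordinates are as in Lemma \ref{lem:wigner}; they need not be identically distributed. All estimates in this section are uniform in $\tau\in[0,1]$.

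Let $X=c_0A$ with $A\in\mc A_N$ and $c_0\in[2^{-1/2},1]$; the case $c_0\ne1$ is needed only in Section \ref{sec:thm2}. For $j\neq l$ we have
\[
N\E|X_{jl}|^2=p:=c_0^2(1+\tau),\qquad N\E X_{jl}X_{lj}=q:=c_0^2(1-\tau).
\]
With $Y=X-z$, $H=(YY^*+\eta^2)^{-1}$ and $\wt H=(Y^*Y+\eta^2)^{-1}$, the resolvent of the Hermitisation is
\[
\mc G=\begin{pmatrix}-i\eta&Y\\Y^*&-i\eta\end{pmatrix}^{-1}=\begin{pmatrix}i\eta H&HY\\Y^*H&i\eta\wt H\end{pmatrix}.
\]
We view it as an $N\times N$ array of $2\times2$ blocks $\mc G_{jl}$. Define
\begin{equation}\label{eq:J}
v=\eta\Tr H,\quad b=\Tr{Y^*H},\quad\xi=\eta+pv,\quad w=z+qb,\quad J=\begin{pmatrix}i\xi&w\\\bar w&i\xi\end{pmatrix},\quad\varrho=\sqrt{\xi^2+|w|^2}.
\end{equation}
The self-consistent equation for $(v,b)$ becomes unstable as $\tau\to0$. However, $J/\varrho$ is unitary, and this gives an upper bound on $\mc G$ without a stability analysis.

\begin{lemma}[Resolvent estimates]\label{lem:G}
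Fix $c>0$. Simultaneously for $|z|\le10$ and $N^{-1+c}\le\eta\le1$, we have $\varrho\ge1/10$ w.o.p.\ and $\max_j\|\mc G_{jj}+J^{-1}\|\prec(N\eta)^{-1/2}$. In particular
\begin{equation}\label{eq:sc}
v=\xi/\varrho^2+O_\prec((N\eta)^{-1/2}),\qquad b=-\bar w/\varrho^2+O_\prec((N\eta)^{-1/2}).
\end{equation}
For $N^{-2}\le\eta\le N^{-1}$, the entries of $\mc G$ and $|\mc G|$ are $O_\prec(1/N\eta)$, and $N\eta^2H_{jj}\prec1$.
\end{lemma}
\begin{proof}
Let $h_{jl}=\left(\begin{smallmatrix}0&X_{jl}\\\bar X_{lj}&0\end{smallmatrix}\right)$, and let $\mc G^{(j)}$ be the resolvent with the index $j$ removed. The Schur complement formula reads
\[
\mc G_{jj}^{-1}=h_{jj}-\begin{pmatrix}i\eta&z\\\bar z&i\eta\end{pmatrix}-\sum_{l,l'\ne j}h_{jl}\mc G^{(j)}_{ll'}h_{l'j}.
\]
For a fixed $2\times2$ matrix $g$ we have $N\E h_{jl}gh_{lj}=\left(\begin{smallmatrix}pg_{22}&qg_{21}\\qg_{12}&pg_{11}\end{smallmatrix}\right)$. Also $N^{-1}\sum_l\mc G_{ll}=\left(\begin{smallmatrix}iv&\bar b\\b&iv\end{smallmatrix}\right)$ and $\|\mc G\|_{HS}^2=2Nv/\eta$. Since $\mc G-\mc G^{(j)}$ has rank at most two and norm at most $2/\eta$, \eqref{eq:LDE} gives
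\begin{equation}\label{eq:schurG}
\mc G_{jj}^{-1}=-J+O_\prec\Big(\sqrt{\frac{1+v}{N\eta}}\Big).
\end{equation}
By a grid argument this holds simultaneously in $z$ and $\eta$. Note that $v\le2\xi\le2\varrho$.

Let $w_\pm$ be the roots of $x^2-zx+q$, and choose $\varrho_0\in\{0.1,0.3,0.5\}$ at distance at least $0.1$ from both $|w_+|$ and $|w_-|$. Suppose that $\varrho=\varrho_0$ for some $\eta$ in our range. Inverting and averaging \eqref{eq:schurG} gives \eqref{eq:sc} at this $\eta$. Then $2\xi\ge v\ge4\xi-o(1)$, so $\xi=o(1)$ and $|w|=\varrho_0+o(1)$. Hence $b=-1/w+o(1)$, and so $(w-w_+)(w-w_-)=o(1)$. This contradicts the choice of $\varrho_0$. Since $\varrho\ge1$ at $\eta=1$, continuity gives $\varrho>\varrho_0$ throughout. The error in \eqref{eq:schurG} is therefore $o(\varrho)$, and the first claims follow by inversion.

The spectral measure $\mu$ of the Hermitisation at any coordinate vector now satisfies $\mu([-y,y])\le Cy$ for $y\ge N^{-1+c}$. As $c$ is arbitrary, a dyadic decomposition gives the bounds on $H_{jj}$ and on the diagonal entries of $|\mc G|$. The remaining entries are bounded by Cauchy--Schwarz.
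\end{proof}

Next we give a version of the Lindeberg exchange of \cite{TV15}. Let $\partial_e$ be the derivative in the direction $T_e$. A pair $(\Theta,\Xi)$ of smooth functions of $A$, with $\Xi\ge1$, is called \emph{$\Lambda$-regular} if the following hold.
\begin{itemize}
\item Both functions are invariant under conjugation by diagonal matrices with entries $\pm1$. They and their derivatives up to order six are bounded by $N^C$.
\item For every $A\in\mc A_N$, w.o.p., at all matrices obtained from $A$ by multiplying one coordinate by a number in $[0,1]$, we have
\[
|\partial_{e_1}\cdots\partial_{e_n}\Theta|+|\partial_{e_1}\cdots\partial_{e_n}\Xi|\le\Lambda\,\Xi\prod_{j=1}^n\|T_{e_j}\|,\qquad1\le n\le6.
\]
\end{itemize}
Let $d(\nu,\nu')$ be the sum of the absolute differences of the third and of the fourth moments of $\nu$ and $\nu'$.

\begin{lemma}[Exchange estimates]\label{lem:exchange}
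Let $(\Theta,\Xi)$ be $\Lambda$-regular with $1\le\Lambda\le N^{1/4}$, and let $A,A'\in\mc A_N$.
\begin{itemize}
\item[(a)] If only $O(N)$ coordinates have different laws, then $|\E\Theta(A)-\E\Theta(A')|\le C\Lambda N^{-1/2}\E\Xi(A)$.
\item[(b)] Let $A,A'$ have atom distributions $(\nu_1,\nu_2)$ and $(\nu_1',\nu_2')$, possibly depending on $N$, and put $d=N^{-1/2}+d(\nu_1,\nu_1')+\tau^{3/2}d(\nu_2,\nu_2')$. If $\Lambda d=O(1)$, then $\E\Xi(A)\asymp\E\Xi(A')$ and
\[
|\E\Theta(A)-\E\Theta(A')|\le C\Lambda d\,\E\Xi(A').
\]
\end{itemize}
\end{lemma}
\begin{proof}
We change one coordinate $x_e$ at a time and Taylor expand around the matrix $A^0$ with $x_e=0$, which is independent of $x_e$. Exceptional events contribute $O(N^{-D})$ and will be omitted. We have $|\partial_e\log\Xi|\le C\Lambda$ and $|x_e|\le N^{1/10}$, so $\Xi$ varies by at most a factor of two between $A^0$ and the current matrix. The remainder of order $n$ therefore has expectation $O(\Lambda N^{-n/2}\E\Xi)$.

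Taking $n=3$, we see that each exchange alters $\E\Theta$ and $\E\Xi$ by $O(\Lambda N^{-3/2}\E\Xi)$. Thus $\E\Xi$ changes by a bounded factor in $O(N)$ steps, and (a) follows. The same argument applies to $\partial_e^3\Theta$ and $\partial_e^3\Xi$, with an extra factor $\|T_e\|^3$.

Let $e$ belong to an entry $(j,l)$ with $j\ne l$. Then $\partial_e^3\Theta$ is odd under conjugation by $1-2\mb e_j\mb e_j^*$, so its expectation vanishes when all coordinates in row $j$ are Gaussian. By the preceding paragraph and one more Taylor step,
\[
|\E\,\partial_e^3\Theta(A^0)|\le C\Lambda\|T_e\|^3N^{-1/2}\E\Xi ,
\]
and likewise for $\Xi$. (This gain is analogous to the one from unmatched indices in \cite{SX}.) Expanding with $n=5$, we find that exchanging an off-diagonal coordinate alters $\E\Theta$ and $\E\Xi$ by $O(\Lambda dN^{-2}\E\Xi)$. A diagonal coordinate costs $O(\Lambda dN^{-1}\E\Xi)$. Hence $\E\Xi$ changes by at most a factor $e^{C\Lambda d}$ during the whole exchange, and (b) follows by summation.
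\end{proof}

To apply this to eigenvalues we need a lower bound on the least singular value. It is proved in Section \ref{sec:lsv}.

\begin{lemma}\label{lem:lsv}
Let $W$ be a Wigner matrix with a fixed atom distribution. For every $D$ there is a $C$ such that, for large $N$,
\[
\Pb\big(s_{\min}(W+M)<N^{-C}\big)\le N^{-D}
\]
for all deterministic complex $M$ with $\|M\|\le N$. If $\beta=1$ we require $M=M^T$.
\end{lemma}

Conditioning on $W_2$, we deduce that the matrices \eqref{eq:B} and \eqref{eq:A} have the following property:
\begin{equation}\label{eq:lsv}
\text{for every $D$ there is a $C$ with }\sup_{|z|\le10}\Pb\big(s_{\min}(A-z)<N^{-C}\big)=O(N^{-D}).
\end{equation}
Let $u_\eta(z)=\frac12\log\det(|A-z|^2+\eta^2)$. Girko's formula and its regularisation are
\[
L_f=\frac1{2\pi}\int\nabla^2f(w)\,u_0(z_0+rw)\,d^2w,\qquad\wt L_f=\frac1{2\pi}\int\nabla^2f(w)\,u_\eta(z_0+rw)\,d^2w,\qquad\eta=N^{-1-\epsilon}.
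\]
Since $\nabla^2u_\eta/2\pi$ is a positive measure of mass $N$, we have $|\wt L_f|\le N\|f\|_\infty$.

\begin{lemma}[Regularisation]\label{lem:reg}
Let $0<\epsilon<1/100$, $|z_0|\le5$ and $N^{-2}\le r=o(1)$. The pair $(\Phi(\wt{\mb L}),\Omega(\wt{\mb L}))$ is $N^{7\epsilon}$-regular. If $A\in\mc A_N$ satisfies \eqref{eq:lsv}, then $\E|\mb L-\wt{\mb L}|^n\le C_nN^{-\epsilon/6}$ for all $n\ge1$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:G} the entries of $\mc G$ are $O_\prec(N^\epsilon)$. By the resolvent identity this persists when one coordinate is multiplied by a number in $[0,1]$. A derivative of order $n$ of $u_\eta$ is a sum of boundedly many products of $n$ entries of $\mc G$, which proves the first claim. In the same way $(N\eta^2H_{jj},1)$ is $N^{7\epsilon}$-regular.

We now show that for almost every $|z|\le10$,
\begin{equation}\label{eq:wegner}
\E N\eta^2H_{jj}\le N^{-\epsilon/5+o(1)}.
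\end{equation}
The argument is modelled on the Hermitian one in \cite{APSSS}. Take $j=1$. By Lemma \ref{lem:exchange}(a) we may assume that the first column $(x_0,\mb x)$ of $W_1$ is Gaussian. For almost every $z$, both $Y=A-z$ and its lower right minor $Y'$ are almost surely invertible. Condition on all other coordinates and write
\begin{equation}\label{eq:block}
Y=\begin{pmatrix}x_0+b_0&(\mb x+\mb c)^*\\\mb x+\mb b&Y'\end{pmatrix},\quad R=Y'^{-1},\quad S=x_0+b_0-(\mb x+\mb c)^*R(\mb x+\mb b).
\end{equation}
Then
\begin{equation}\label{eq:column}
H_{11}\le\|Y^{-1}\mb e_1\|^2=U/|S|^2,\qquad U=1+\|R(\mb x+\mb b)\|^2.
\end{equation}
If $\beta=2$, the variables $x_0$, $\mb x^*R\mb x$, $\mb x^*R\mb b$ and $\mb c^*R\mb x$ are uncorrelated. If $\beta=1$, then $R=R^T$, the first three are uncorrelated, and the last two coincide. In both cases
\[
\E|S|^2\ge N^{-1}\big(1+N^{-1}\|R\|_{HS}^2+\|R\mb b\|^2\big)=N^{-1}\E U .
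\]
By Markov's inequality and \eqref{eq:CW}, outside an event of probability $O(N^{-\epsilon/5})$ we have $U\le N^{\epsilon/5}\E U$ and $|S|^2\ge N^{-1-4\epsilon/5}\E U$. Then $N\eta^2H_{11}\le N^{-\epsilon}$. Since also $N\eta^2H_{11}\prec1$, we obtain \eqref{eq:wegner}.

Summing over singular values gives
\[
0\le u_\eta-u_0\le C\eta^2\tr H\cdot\log\big(2+\eta/s_{\min}(Y)\big).
\]
Both factors on the right are $O_\prec(1)$, by Lemma \ref{lem:G} and \eqref{eq:lsv}, and the first has expectation at most $N^{-\epsilon/5+o(1)}$. Off an event of probability $O(N^{-D})$, the $n$-th moment of $u_\eta-u_0$ is thus at most $N^{-\epsilon/6}$. After integration over $w$ the exceptional event is negligible by Cauchy--Schwarz. Indeed, $u_0(z)=\sum_j\log|z_j-z|$, so the $L^{2n}$ norms of $u_0(z_0+r\,\cdot)$ and $u_\eta(z_0+r\,\cdot)$ on a fixed disc are at most $CN\log(N+\|A\|)$.
\end{proof}

For random vectors we write $\mb X\approx\mb Y$ if
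\[
\E\Omega(\mb X)\asymp\E\Omega(\mb Y)\qquad\text{and}\qquad|\E\Phi(\mb X)-\E\Phi(\mb Y)|\le C(\log N)^{-1/2}\E\Omega(\mb Y).
\]
This relation is symmetric and transitive. It holds whenever $\E|\mb X-\mb Y|^n\le C_nN^{-c}$ for all $n\ge1$, because
\[
|\Phi(\mb x)-\Phi(\mb y)|\le C|\mb x-\mb y|(1+|\mb x-\mb y|)^m\Omega(\mb y)^{1/2},\qquad\Omega(\mb x)\le C\Omega(\mb y)+C|\mb x-\mb y|^{2m}.
\]

\section{Proof of Theorem \ref{thm1}}
We must show that $\mb L(A)\approx\mb L(B)$. We may assume $\omega\le1/4$. Put
\[
E=\Re z_0,\qquad\ell=N^{-\omega/3},\qquad t=\ell^{1/10},\qquad t_0=\sqrt t,\qquad\epsilon=\omega/600 .
\]
By Gauss quadrature there is a finitely supported law $\nu$ with the same first four moments as $\nu_1$. Start the Ornstein--Uhlenbeck process from a Wigner matrix $W(0)$ with atom distribution $\nu$, let $\bs\lambda(s)$ be its spectrum, and put $\bs\lambda=\bs\lambda(t_0+t)$. Let $V$ be an independent Gaussian Wigner matrix, and for $\mb x\in\R^N$ write $\wt{\mb L}[\mb x]=\wt{\mb L}(\mb x+i\sqrt\tau V)$. Lemma \ref{lem:reg}, Lemma \ref{lem:exchange}(b) with $d=O(t_0)$, and the invariance of $V$ give
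\begin{equation}\label{eq:step1}
\mb L(A)\approx\wt{\mb L}(A)\approx\wt{\mb L}\big(W(t_0+t)+i\sqrt\tau V\big)\overset d=\wt{\mb L}[\bs\lambda].
\end{equation}
The same holds for $B$ with $\nu$ Gaussian, and everything below applies to both choices of $\nu$.

The first lemma says that $\wt{\mb L}[\bs\lambda]$ is sensitive only to the $\lambda_j$ near $E$.

\begin{lemma}\label{lem:local}
Let $\mb d\in\R^N$ be random, with $(\bs\lambda,\mb d)$ independent of $V$. Suppose that $d_j\prec(Nt)^{-1}$ for all $j$, and that $d_j\prec\ell/(Nt^2)$ when $|\lambda_j-E|\le\ell$. Then $\wt{\mb L}[\bs\lambda+\mb d]-\wt{\mb L}[\bs\lambda]\prec t$.
\end{lemma}
\begin{proof}
Let $\theta\in[0,1]$ and $z=z_0+O(r)$, and let $u_\eta$ and $\mc G$ refer to the matrix $\bs\lambda+\theta\mb d+i\sqrt\tau V$. By a grid argument the bounds below hold simultaneously in $\theta$ and $z$. We have
\[
\partial_\theta u_\eta(z)=\tfrac12\sum_jd_j\tr(\sigma_X\mc G_{jj}).
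\]
At $\theta=0$, Lemma \ref{lem:G} and the invariance of $V$ give $\tr|\mc G|\prec N^{1+\epsilon}$. As $\theta$ varies, each singular value moves by at most $\|\mb d\|_\infty$. Therefore
\begin{equation}\label{eq:tracenorm}
\sum_j\|\mc G_{jj}\|\le\tr|\mc G|\prec(1+\|\mb d\|_\infty/\eta)N^{1+\epsilon}\prec N/t^2 .
\end{equation}
The indices with $|\lambda_j-E|\le\ell$ thus contribute $O_\prec(\ell/t^4)$.

For the other indices we use the Schur complement formula. By interlacing, $\tr|\mc G^{(j)}|\le\tr|\mc G|+C/\eta\prec N/t^2$. The off-diagonal entries now come only from $\sqrt\tau V$, so by \eqref{eq:LDE} the quadratic form in that formula is $O_\prec(\tau N^{-1}\tr|\mc G^{(j)}|)$. Since $N^{-\omega}=\ell^3$, we get $\mc G_{jj}^{-1}=(\lambda_j-E)\sigma_X+O_\prec(\ell^3/t^2)$, and hence
\[
\tfrac12\tr(\sigma_X\mc G_{jj})=(\lambda_j-E)^{-1}+O_\prec(\ell/t^2),\qquad|\lambda_j-E|>\ell .
\]
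Altogether
\[
\partial_\theta u_\eta(z)=\sum_{|\lambda_j-E|>\ell}\frac{d_j}{\lambda_j-E}+O_\prec(\ell/t^4).
\]
The sum need not be small, but it does not depend on $z$, and so it vanishes when integrated against $\nabla^2f$.
\end{proof}

The coupling of Lemma \ref{lem:coupling} leaves a random shift of order $1/N$, which matters in the weak regime. As in \cite{BEYY}, we use the fact that this shift has large Gaussian fluctuations. We obtain them by the method of characteristics; compare \cite{HL,Bou}.

\begin{lemma}\label{lem:shift}
There are deterministic numbers $a_N$ and $\varsigma\asymp\sqrt{\log N}$, not depending on $\nu$, and a standard Gaussian variable $g$, independent of $W(0)$ and determined by the process up to time $t_0$, such that
\[
\zeta(\bs\lambda(t_0))=\zeta_0+\varsigma g+O_\prec(N^{-1/4}),\qquad\zeta_0=a_N+c_*\Im\tr\log\big(W(0)-E^{t_0+t}\big).
\]
\end{lemma}
\begin{proof}
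Let $m_s$ and $m_{sc}$ be the Stieltjes transforms of the empirical measure of $\bs\lambda(s)$ and of $\rho_{sc}$. For $s\le t_0$ put $w_s=E^{t_0+t-s}$, so that $\dot w_s=-m_{sc}(w_s)-w_s/2$ and $\Im w_s\asymp t_0+t-s$. With all functions evaluated at $w_s$, It\^o's formula gives
\[
d\sum_j\log(\lambda_j(s)-w_s)=dM_s-\frac N2\big[(m_s-m_{sc})^2+1-m_{sc}^2\big]ds+\Big(\frac12-\frac1\beta\Big)m_s'\,ds,
\]
where $dM_s=\sqrt{2/(\beta N)}\sum_j(\lambda_j(s)-w_s)^{-1}db_j$. By \eqref{eq:rigid}, the drift equals a deterministic function not depending on $\nu$, up to $O_\prec(N^{-1}t^{-4})$.

By L\'evy's theorem, $d\Im M_s=\sqrt{q_s}\,d\wt b_s$ for a Brownian motion $\wt b$ independent of $W(0)$, where
\[
q_s=\frac2{\beta N}\sum_j\Big(\Im\frac1{\lambda_j(s)-w_s}\Big)^2=\bar q_s+O_\prec\Big(\frac1{Nt^3}\Big),\qquad\bar q_s=\frac2\beta\int\Big(\Im\frac1{x-w_s}\Big)^2\rho_{sc}(x)dx\asymp\frac1{\Im w_s}.
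\]
Define $\varsigma g=c_*\int_0^{t_0}\sqrt{\bar q_s}\,d\wt b_s$, so that $\varsigma^2\asymp\log(t_0/t)$. The difference $c_*\Im M_{t_0}-\varsigma g$ has quadratic variation at most $C\int|q_s-\bar q_s|ds\prec(Nt^3)^{-1}$. The Burkholder--Davis--Gundy inequality completes the proof.
\end{proof}

At time $t_0$, start $\bs\mu(s)$ from an independent Gaussian spectrum and drive it by the same Brownian motions as $\bs\lambda(s)$. For $a\in\R$ define
\[
\bs\mu^a=\bs\mu(t_0+t)+\frac{a-\zeta(\bs\mu(t_0))}N,\qquad F(a)=\E\Phi(\wt{\mb L}[\bs\mu^a]),\qquad G(a)=\E\Omega(\wt{\mb L}[\bs\mu^a]).
\]
These functions do not depend on $\nu$, and they satisfy $1\le G\le N^C$ and $|F|\le CG^{1/2}$. By Lemmas \ref{lem:wigner}, \ref{lem:coupling} and \ref{lem:shift}, the vector $\mb d=\bs\mu^{\zeta_0+\varsigma g}-\bs\lambda$ satisfies the hypotheses of Lemma \ref{lem:local}. With \eqref{eq:step1} this gives
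\[
\mb L(A)\approx\mb Z:=\wt{\mb L}[\bs\mu^{\zeta_0+\varsigma g}].
\]
Put $F_\varsigma(a)=\E F(a+\varsigma g)$ and $G_\varsigma(a)=\E G(a+\varsigma g)$. Since $\zeta_0$, $g$ and $(\bs\mu,V)$ are independent,
\[
\E\Phi(\mb Z)=\E F_\varsigma(\zeta_0),\qquad\E\Omega(\mb Z)=\E G_\varsigma(\zeta_0).
\]

It remains to compare these expectations for the two choices of $\nu$. In terms of Hermite polynomials, $F_\varsigma^{(n)}(a)=\varsigma^{-n}\E[\mathrm{He}_n(g)F(a+\varsigma g)]$, and likewise for $G$. Cauchy--Schwarz gives $|F_\varsigma^{(n)}|\le C\varsigma^{-n}G_\varsigma^{1/2}$. Splitting the expectation at $|g|=C'\sqrt{\log N}$ with $C'$ large gives
\[
|G_\varsigma^{(n)}|\le C(\varsigma^{-2}\log N)^{n/2}G_\varsigma+1\le CG_\varsigma .
\]
The derivatives of $\zeta_0$ with respect to $W(0)$ are polynomials in the entries of $(W(0)-E^{t_0+t})^{-1}$. By Lemma \ref{lem:wigner} and the resolvent identity they are $O(1)$ w.o.p., also after one coordinate is multiplied by a number in $[0,1]$. Thus $(\varsigma F_\varsigma(\zeta_0),G_\varsigma(\zeta_0))$ is a $C$-regular pair for the Hermitian class $\tau=0$. By Lemma \ref{lem:exchange}(b) with $d=O(1)$, replacing $\nu$ by the Gaussian law changes $\E G_\varsigma(\zeta_0)$ by a bounded factor, and it changes $\E F_\varsigma(\zeta_0)$ by $O(\varsigma^{-1}\E G_\varsigma(\zeta_0))$. Hence $\mb L(A)\approx\mb L(B)$. \qed

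\section{Analysis of $s_{\min}(W+M)$}\label{sec:lsv}
In this section we prove Lemma \ref{lem:lsv}. The scheme, decoupling followed by inverse Littlewood--Offord theory, comes from \cite{CTV,N,NO,V}; see also \cite{Han} for Wigner pencils. We give a proof because we need a Hermitian random part together with a non-Hermitian shift.

Let $\nu$ be the atom distribution and $\psi=1-|\hat\nu|^2$. Then $\psi$ is even, $|\hat\nu|\le e^{-\psi/2}$ and $\psi(s+s')\le2\psi(s)+2\psi(s')$. Let $\chi^\mu$ be the compound Poisson variable with characteristic function $e^{-\mu\psi}$. Following \cite[Section 4]{TV08}, for a complex vector $\mb u$ put
\[
P_\mu(\mb u,\delta)=\E\exp\Big(-\frac1{2\delta^2}\Big|\sum_j\chi_j^\mu u_j\Big|^2\Big)=\E_\theta\exp\Big(-\mu\sum_j\psi\big(\Re(\theta u_j)/\delta\big)\Big),
\]
where $\Re\theta$ and $\Im\theta$ are independent standard Gaussians. Write $\cup$ for concatenation. The two expressions show respectively that
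\begin{equation}\label{eq:P}
P_\mu(\mb u,\delta)P_\mu(\mb u',\delta)\le P_\mu(\mb u\cup\mb u',2\delta),\qquad P_{2\mu}(\mb u\cup\mb u',\delta)\le P_\mu(\mb u+\mb u',\delta).
\end{equation}
If independent real variables $x_j$ have characteristic functions bounded by $e^{-\psi/2}$, the same Fourier identity gives $\Pb(|\sum x_ju_j-a|\le\delta)\le2P_{1/2}(\mb u,\delta)$ for all $a$.

Define $\sbp$ using $\chi=\chi^{1/4}$ if $\beta=1$, and $\chi=\chi_1^{1/4}+i\chi_2^{1/4}$ if $\beta=2$. Let $y_j=x_j$, respectively $y_j=x_j+ix_j'$, with all $x_j,x_j'$ independent and as above. We claim that
\begin{equation}\label{eq:smallball}
\Pb\Big(\Big|\sum y_jv_j-a\Big|\le\delta\Big)\le C\sbp(\mb v,\delta),\qquad\Pb\Big(\Big|\sum(\bar y_jv_j+y_jw_j)-a\Big|\le\delta\Big)\le C\sbp(\mb v,\delta)^{1/4},
\end{equation}
where $\mb w$ is arbitrary if $\beta=2$, and $\mb w=\mb v$ if $\beta=1$.

Covering the plane by discs shows that $P_{1/4}(\mb v,2\delta)$, respectively $P_{1/4}(\mb v\cup i\mb v,2\delta)$, is at most $C\sbp(\mb v,\delta)$. This gives the first bound, and also the second when $\beta=1$. When $\beta=2$, conditioning on either the real or the imaginary parts of the $y_j$ bounds the second probability by $2\min_\pm P_{1/2}(\mb v\pm\mb w,\delta)$. By \eqref{eq:P},
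\[
P_{1/2}(\mb v+\mb w,\delta)P_{1/2}(\mb v-\mb w,\delta)\le P_{1/4}(\mb v,\delta)\le P_{1/4}(\mb v\cup i\mb v,2\delta)^{1/2},
\]
which proves \eqref{eq:smallball}.

Now let $Y=\sqrt{\beta N}(W+M)$, and let $Y'$ be a principal minor of size $N-1$. We have $\|Y\|\le N^2$ w.o.p. Partition the indices of $Y'$ into blocks of size $\asymp N^{9/10}$.

\begin{lemma}\label{lem:structure}
For every integer $D$ there is a $C_1$ such that the following holds w.o.p. If $\mb v$ is a unit vector and $Y'\mb v$ or $Y'^T\mb v$ is supported on a single block $J$, then $\sbp(\mb v_I,N^{-C_1})\le N^{-D}$ for some block $I\ne J$.
\end{lemma}
\begin{proof}
We treat $Y'$; the transpose is handled identically. Fix $J$, and put
\[
\sbp_*(\mb v,\delta)=\min_{I\ne J}\sbp(\mb v_I,\delta),\qquad\delta_n=N^{-3n},\qquad C_1=3(10D+2).
\]
Suppose that $\sbp_*(\mb v,N^{-C_1})>N^{-D}$. By the pigeonhole principle there are $2\le n\le10D+2$ and a dyadic number $p\in[N^{-D}/2,1]$ such that
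\begin{equation}\label{eq:level}
\sbp_*(\mb v,\delta_n)\ge p,\qquad\sbp_*(\mb v,\delta_{n-1})\le2N^{1/10}p .
\end{equation}
There are at most $N$ triples $(J,n,p)$, so we may fix one. Let $\mc S$ be the set of unit vectors satisfying \eqref{eq:level}.

We build a net for $\mc S$ block by block. For $I\ne J$ let $l=\lfloor\|\mb v_I\|/\delta_n\rfloor$. If $l=0$ we approximate $\mb v_I$ by zero. Otherwise we apply Lemma \ref{lem:ILO} to $\mb v_I/\|\mb v_I\|$, with radius $1/l$ and $c=1/20$, and multiply the centres by $l\delta_n$. In this way the possible $\mb v_I$ are covered by $e^{o(|I|)}\max(1,N^{-2/5}/p)^{|I|}$ balls of radius $2\delta_n$ in $\ell^\infty$. On $J$ we use a grid with $N^{O(|J|)}=e^{o(N)}$ points. Hence $\mc S$ contains a $4\delta_n$-net $\mc S'$ in $\ell^\infty$ with
\[
|\mc S'|\le e^{o(N)}\max(1,N^{-2/5}/p)^N .
\]

If $\|Y'\|\le N^2$ and $Y'\mb v$ is supported on $J$ for some $\mb v\in\mc S$, then some $\mb v'\in\mc S'$ satisfies $|(Y'\mb v')_j|\le\delta_{n-1}$ for all $j\notin J$. Fix $\mb v'$ and a block $I$. Condition on all coordinates except those of the entries $(j,l)$ with $j\notin I\cup J$ and $l\in I$. The events for different rows $j\notin I\cup J$ are then independent.

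If $p<N^{-2/5}$, choose $I$ to attain $\sbp_*(\mb v',\delta_{n-1})$. By \eqref{eq:smallball} each row has probability at most $CN^{1/10}p$. Since $p^{-O(N^{9/10})}=e^{o(N)}$, the union bound over $\mc S'$ gives $(CN^{-3/10})^Ne^{o(N)}$.

If $p\ge N^{-2/5}$, choose $I$ with $\|\mb v'_I\|\ge N^{-1/2}$. By the Paley--Zygmund inequality each row has probability at most $1-c$, and the union bound gives $(1-c)^Ne^{o(N)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lsv}]
By an arbitrarily small generic scalar shift of $M$ and Fatou's lemma, we may assume that $Y$ and its principal minors are almost surely invertible. It is enough to bound each column of $Y^{-1}$, say the first. In the notation of \eqref{eq:block} and \eqref{eq:column} we have $\|Y^{-1}\mb e_1\|\le2N^2\|R\|/|S|$ w.o.p. Condition on $x_0$ and on a $Y'$ for which Lemma \ref{lem:structure} holds. Since $D$ is arbitrary, it suffices to show that
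\[
\pi_0:=\Pb\big(4|S|\le N^{-2C_1-1}\|R\|\big)\le CN^{-D/16}.
\]

Some row $\mb u=R^T\mb e_l$ of $R$ has norm at least $\|R\|/N$. Since $Y'^T\mb u=\mb e_l$, there is a block $J$ with $\sbp(\mb u_J,N^{-C_1}\|\mb u\|)\le N^{-D}$. Let $\mb x'$ be an independent copy of $\mb x$, and put
\[
\mb y=\mb x-\mb x',\qquad\mb v=R\mb y_J,\qquad\mb w=R^T\bar{\mb y}_J,
\]
where $\mb y_J$ is extended by zero. If $\beta=1$ then $\mb w=\mb v$. Consider the four vectors that agree with $\mb x$ or $\mb x'$ on $J$, and with $\mb x$ or $\mb x'$ off $J$. By two applications of Cauchy--Schwarz, the event defining $\pi_0$ holds for all four with probability at least $\pi_0^4$. Taking the alternating sum of the four values of $S$ gives
\[
\pi_0^4\le\Pb\Big(\Big|\sum_{j\notin J}(\bar y_jv_j+y_jw_j)\Big|\le N^{-2C_1-1}\|R\|\Big).
\]
We have $v_l=\sum_{j\in J}u_jy_j$. By \eqref{eq:smallball} and the choice of $J$, it follows that $\|\mb v\|\ge N^{-C_1-1}\|R\|$ except with probability $CN^{-D}$. Fix such a $\mb y_J$. Since $Y'\mb v$ is supported on $J$, there is a block $I\ne J$ with $\sbp(\mb v_I,N^{-C_1}\|\mb v\|)\le N^{-D}$. The second bound in \eqref{eq:smallball}, applied to $\mb y_I$, now gives $\pi_0^4\le CN^{-D/4}$.
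\end{proof}

\section{Analysis of $\rho^{(k)}$}
We now prove the version of the Gauss-divisible theorem of Maltsev and Osman \cite{MO} that we need. The method is theirs. Their hypotheses do not hold uniformly as $\tau\to0$, but for a large Gaussian component we can do without them.

\begin{lemma}\label{lem:divisible}
For every $k$ there is a $\delta>0$ with the following property. Let $X$ be deterministic with $\|X\|\le20$, and let $H=(XX^*+\eta^2)^{-1}$ and $\wt H=(X^*X+\eta^2)^{-1}$. Suppose that $\eta\ge N^{-\delta}$, $t\le1$ and $t\Tr H=1$. Put
\[
a_1=\eta^2\Tr{H\wt H},\qquad a_2=\Tr{H^2X},\qquad a_3=\Tr{H^2},\qquad\sigma=a_1+|a_2|^2/a_3 .
\]
Then the $k$-point function of $X+\sqrt tG$ satisfies
\[
(N\sigma)^{-k}\rho^{(k)}\big(\bs\zeta/\sqrt{N\sigma}\big)=\det[K_\infty(\zeta_j,\zeta_l)]+o(1),
\]
uniformly in $X$ and $t$, and locally uniformly in $\bs\zeta\in\C^k$.
\end{lemma}
\begin{proof}
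We write $O_*(x)$ for $O(N^{C\delta}x)$, and $c_k$ for positive constants depending only on $k$. We have $t\ge\eta^2$, $a_1\ge c\eta^2$, $a_3\ge c$ and $a_1,a_2,a_3=O_*(1)$. Put $\mb z=\bs\zeta/\sqrt\sigma$ and $\mb w=\mb z/\sqrt N$. Then $a_1|z_j|^2$ and $|a_2z_j|^2/a_3$ are bounded. Let
\[
D_j=\det(X_jX_j^*+\eta^2),\quad h_0(z)=-\Re\big[2\sqrt N\bar z\Tr{HX}+\bar z^2\Tr{(HX)^2}\big],\quad h(z)=h_0(z)+\frac{\Re(a_2^2\bar z^2)}{a_3}.
\]
Up to unitary conjugation, $X_j\oplus0$ is a perturbation of $X$ of rank at most $2j$. Replacing $X$ by $X_j$ therefore changes every normalised trace below by $O_*(N^{-1})$, uniformly in the vectors $\mb v_l$.

\emph{The spherical integrals.} Let $I_j$ be the total mass of the $j$-th measure in \eqref{eq:rho}, and $\mu_j$ its normalisation. Put $Y=X_{j-1}-w_j$, and let $\mb x$ be a complex Gaussian vector with covariance $\Sigma=\frac tN(Y^*Y+\eta^2)^{-1}$. If $\varphi$ is the density of $\|\mb x\|^2$, polar coordinates give
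\begin{equation}\label{eq:Ij}
I_j=\frac{e^{N\eta^2/t}\varphi(1)}{\pi\det(Y^*Y+\eta^2)}.
\end{equation}
Taylor expansion in $w_j$, using $X\wt H=HX$ and $X\wt HX^*=1-\eta^2H$, gives
\begin{gather*}
\log\det(Y^*Y+\eta^2)=\log D_{j-1}+h_0(z_j)+a_1|z_j|^2+O_*(N^{-1/2}),\\
\tr\Sigma=1+2tN^{-1/2}\Re(a_2\bar z_j)+O_*(N^{-1}),\qquad\tr\Sigma^2=t^2a_3/N+O_*(N^{-3/2}).
\end{gather*}
The characteristic function of $\|\mb x\|^2$ is $\det(1-is\Sigma)^{-1}$, and all eigenvalues of $\Sigma$ are $N^{-1+O(\delta)}$. In the Fourier inversion formula the range $|s|>N^{3/5}$ is negligible, and elsewhere we expand the logarithm. This gives
\[
\varphi(1)=(2\pi\tr\Sigma^2)^{-1/2}\Big[\exp\Big(-\frac{(\tr\Sigma-1)^2}{2\tr\Sigma^2}\Big)+O_*(N^{-1/2})\Big].
\]
The exponent is bounded, and $2(\Re x)^2=|x|^2+\Re(x^2)$. Hence
\begin{equation}\label{eq:Iasymp}
I_j=(1+o(1))\sqrt{\frac N{2\pi^3t^2a_3}}\;\frac{e^{N\eta^2/t}}{D_{j-1}}\,e^{-h(z_j)-|\zeta_j|^2}.
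\end{equation}

Let $M$ be Hermitian with $\|M\|=O_*(1)$. Apply \eqref{eq:Ij} with $\Sigma^{-1}$ replaced by $\Sigma^{-1}\mp\sqrt NM$. The new density is at most $O_*(N)$, being that of a sum of independent exponential variables with means $N^{-1+O(\delta)}$. Thus
\[
\int e^{\pm\sqrt N\mb v^*M\mb v}d\mu_j\le N^C\det(1\mp\sqrt N\Sigma M)^{-1}\le\exp\big(\pm\sqrt N\tr\Sigma M+O_*(1)\big).
\]
So $|\mb v^*M\mb v-\tr\Sigma M|\le N^{-1/4}$ outside a set of $\mu_j$-measure $e^{-N^{1/5}}$. Jacobi's identity for minors, applied to the Hermitisation of $X_{j-1}$, gives
\[
D_j/D_{j-1}=\eta^2(\mb v_j^*H_{j-1}\mb v_j)(\mb v_j^*\wt H_{j-1}\mb v_j)+|\mb v_j^*H_{j-1}X_{j-1}\mb v_j|^2 ,
\]
where $H_{j-1},\wt H_{j-1}$ are formed from $X_{j-1}$. This ratio is always $O_*(1)$. Outside the exceptional sets it satisfies
\begin{equation}\label{eq:ratio}
D_j/D_{j-1}=t^2(a_1a_3+|a_2|^2)+O_*(N^{-1/4})=(1+o(1))\,t^2a_3\sigma .
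\end{equation}

\emph{The integral $\Psi$.} Put $Y=X_k$ in \eqref{eq:dual} and write $Q=(\eta^2+R/\sqrt N)^{1/2}U$, with $R$ Hermitian and $U$ unitary. Then $dQ=c_kN^{-k^2/2}dR\,dU$. The matrix in \eqref{eq:dual} is $\mc D+\mc P$, where $\mc P=\left(\begin{smallmatrix}0&\mb w\\-\bar{\mb w}&0\end{smallmatrix}\right)$ and
\[
\mc D^{-1}=\begin{pmatrix}Q^*&Y\\-Y^*&Q\end{pmatrix}\begin{pmatrix}(QQ^*+YY^*)^{-1}&0\\0&(Q^*Q+Y^*Y)^{-1}\end{pmatrix}.
\]
Let $x_l$ be the eigenvalues of $QQ^*$, and let $\phi(x)=-x/t+N^{-1}\log\det(YY^*+x)$. At $\mb w=0$ the integrand is $\exp(N\sum_l\phi(x_l))$. The function $\phi$ is concave, with $\phi'(\eta^2)=O_*(N^{-1})$, $\phi''(\eta^2)=-a_3+O_*(N^{-1})$, and $\phi''\le-c$ on $[0,3]$.

For $\|R\|\le N^{1/3}$, we expand $\phi$ and $\tr\log(1+\mc D^{-1}\mc P)$ to second order. The integrand equals $e^{kN\phi(\eta^2)+\sum_jh_0(z_j)}$ times
\begin{equation}\label{eq:expand}
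\exp\Big\{-\frac{a_3}2\tr R^2+\tr R(\bar a_2\mb z+a_2U\bar{\mb z}U^*)+a_1\tr\mb zU\bar{\mb z}U^*+O_*\Big(\frac{1+\|R\|^3}{\sqrt N}\Big)\Big\}.
\end{equation}
In this region the error is $o(1+\|R\|^2)$.

For $\|R\|>N^{1/3}$ we use that the singular values of $\mc D$ are $\sqrt{x_l+s^2}$, each taken twice, where $s$ runs over those of $Y$. Adding $\mc P$ increases their squares by at most $O_*(N^{-1/2})(1+x_l)$. With $y_l=|x_l-\eta^2|$, the modulus of the integrand is therefore at most
\[
e^{kN\phi(\eta^2)}\prod_l\exp\big\{-cN\min(y_l,y_l^2)+O_*(\sqrt N)(1+y_l)\big\}.
\]
Since $\max y_l>N^{-1/6}$, this region contributes at most $e^{kN\phi(\eta^2)-cN^{2/3}}$. This is negligible because $h_0=O_*(\sqrt N)$.

The Gaussian integral of \eqref{eq:expand} over $R$ produces $c_ka_3^{-k^2/2}$, turns $h_0$ into $h$, and turns $a_1$ into $\sigma$. Hence
\begin{equation}\label{eq:Psi}
\Psi(\mb w;X_k)=c_k\Big(\frac N{t^2a_3}\Big)^{k^2/2}D_k^k\,e^{-kN\eta^2/t+\sum_jh(z_j)}\Big[\int e^{\tr\bs\zeta U\bar{\bs\zeta}U^*}dU+o(1)\Big].
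\end{equation}
By the Harish-Chandra--Itzykson--Zuber formula, the last integral is $c_k\det[e^{\zeta_j\bar\zeta_l}]/|\Delta(\bs\zeta)|^2$.

Now insert \eqref{eq:Iasymp} and \eqref{eq:Psi} into \eqref{eq:rho}. The determinants combine into $\prod_j(D_j/D_{j-1})^j$, whose integral is $(1+o(1))(t^2a_3\sigma)^{k(k+1)/2}$ by \eqref{eq:ratio}. Since $|\Delta(\mb w)|^2=(N\sigma)^{-k(k-1)/2}|\Delta(\bs\zeta)|^2$, we obtain
\[
(N\sigma)^{-k}\rho^{(k)}(\mb w)=c_k\det[K_\infty(\zeta_j,\zeta_l)]+o(1).
\]
The Ginibre ensemble, for which $X=0$ and $t=\eta=\sigma=1$, shows that $c_k=1$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}
We begin with the Gaussian ensemble. Case (i) of the next lemma is due to \cite{FKS1,ACV}. We include a short derivation because we need arbitrary sequences $\tau_N$.

\begin{lemma}\label{lem:gauss}
In both cases of Theorem \ref{thm2}, the rescaled correlation functions of $B$ converge locally uniformly to $\det[K_\alpha(w_j,w_l)]$.
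\end{lemma}
\begin{proof}
The eigenvalues of $B$ have density proportional to $|\Delta(\mb z)|^2\prod_je^{-N(x_j^2+y_j^2/\tau)/2}$. They are therefore determinantal, and the kernel is the projection onto the functions $P(z)e^{-N(x^2+y^2/\tau)/4}$ with $\deg P<N$. For $z=x+iy$ define a unit vector in $L^2(\R)$ by
\[
\varphi_z(s)=(\pi h)^{-1/4}e^{-(s-a)^2/2h+ib(s-a)},\qquad h=\frac{2\tau}N,\quad a=\sqrt{1+\tau}\,x,\quad b=-\frac{\sqrt{1+\tau}\,y}h .
\]
By Plancherel's theorem, $\psi\mapsto(2\pi)^{-1/2}(\varphi_z,\psi)$ is an isometry into $L^2(da\,db)$. A Gaussian integration shows that it maps a polynomial times $e^{-Ns^2/4}$ to a polynomial in $z$ of the same degree times $e^{-N(x^2+y^2/\tau)/4}$, up to a fixed unimodular function of $z$. We may thus use the kernel
\[
\frac{1+\tau}{2\pi h}\,(\varphi_z,\Pi_N\varphi_{z'}),
\]
where $\Pi_N$ is the GUE projection onto the first $N$ Hermite functions.

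In case (i), centre $s$ at $E\sqrt{1+\tau}$ and measure it in units of $r$. By the convergence of the GUE kernel to the sine kernel \cite{AGZ}, $\Pi_N$ converges weakly to the Fourier multiplier $1_{[-1,1]}$. Also $h/r^2\to2\alpha$. The vector $\varphi_{E+rw}$ converges in norm, locally uniformly in $w$, to the function with Fourier transform
\[
(2\alpha/\pi)^{1/4}\exp\big\{-\alpha(\lambda+\Im w/2\alpha)^2-i\lambda\Re w\big\}.
\]
The rescaled prefactor tends to $1/(4\pi\alpha)$, and we obtain $K_\alpha$.

In case (ii), note that $\Pi_N$ is the spectral projection of $\mc O=-N^{-2}\partial_s^2+s^2/4$ on $[0,1)$. Since $b^2/N^2+a^2/4=\mc E(z)$, we have
\[
\|(\mc O-\mc E(z))\varphi_z\|\le C\big((N^2h)^{-1/2}+h^{1/2}\big)\le C(N\tau)^{-1/2}.
\]
For $z=z_0+O(r)$ we have $\mc E(z)\le1-\kappa/2$, so $\|(1-\Pi_N)\varphi_z\|\to0$. The prefactor is $1/(\pi r^2)$. Finally, a Gaussian integration gives $(\varphi_{z_0+rw},\varphi_{z_0+rw'})=\pi K_\infty(w,w')$, up to conjugation by unimodular functions.
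\end{proof}

It suffices to prove Theorem \ref{thm2} when $f$ is a product of real functions $f_j\in C_c^\infty(\C)$. This case bounds the expected number of $k$-tuples in compact sets, and the general case then follows by uniform approximation. For a product, inclusion--exclusion writes the sum over distinct indices as a polynomial $\Phi(\mb L)$ of degree $k$ in the linear statistics of products of the $f_j$. We take $m=k$.

Choose a small $\delta$ for which Lemma \ref{lem:divisible} holds at all orders up to $2k$, and put $s=N^{-\delta/4}$. By passing to subsequences we may assume that either $\tau\le s$ for all $N$ or $\tau>s$ for all $N$. In the first case, Lemma \ref{lem:gauss} shows that $\E\Omega(\mb L(B))$ is bounded and identifies the limit of $\E\Phi(\mb L(B))$. Theorem \ref{thm1} then gives the result.

Now let $\tau>s$, so that we are in case (ii). Put $t=2\tau s\ge N^{-\delta/2}$ and
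\[
X=\sqrt{1-\tau s}\,W_1+i\sqrt{\tau(1-s)}\,W_2,\qquad M=X+\sqrt{\tau s}\,(V_1+iV_2)=X+\sqrt tG,
\]
where $G$ is an independent Ginibre matrix. Then $M\in\mc A_N$, and the third and fourth moments of its atom distributions differ from those of $A$ by $O(s)$. Considering the distance from each column to the span of the others gives $\Pb(s_{\min}(M-z)\le x)\le N^3x^2/t$, so $M$ satisfies \eqref{eq:lsv}. Lemmas \ref{lem:exchange}(b) and \ref{lem:reg}, with $\epsilon=\delta/40$, give $\mb L(A)\approx\mb L(M)$.

We evaluate the moments of $\mb L(M)$ by conditioning on $X$ and applying Lemma \ref{lem:divisible} to $X-z_0$. Events of probability $O(N^{-D})$ do not affect these moments. The proof is therefore completed by the following lemma.

\begin{lemma}
W.o.p., $X-z_0$ satisfies the hypotheses of Lemma \ref{lem:divisible}, and $N\sigma r^2=1+o(1)$.
\end{lemma}
\begin{proof}
The norm bound follows from Lemma \ref{lem:wigner}. We use the notation \eqref{eq:J}, in which now $p=1+\tau-t$ and $q=1-\tau$. Let $z=x+iy$ satisfy $|z-z_0|\le N^{-1/4}$, so that $\mc E(z)\le1-\kappa/2$. Let $N^{-\delta}\le\eta\le1$, and put $P=\xi/v=p+1/\Tr H\asymp1$. Since $v\ge c\eta$, \eqref{eq:sc} gives $\varrho^2=P+O_*(N^{-1/2})$ w.o.p. Hence
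\[
Pb+q\bar b=-\bar z+O_*(N^{-1/2}),\qquad P(v^2+|b|^2)=1+O_*(N^{-1/2}).
\]

Suppose that $t\Tr H\le1$, or equivalently $P\ge1+\tau$. Then $P-q\ge2\tau$, and
\begin{equation}\label{eq:b}
b=-\frac x{P+q}+\frac{iy}{P-q}+O_*(N^{-1/2}).
\end{equation}
The functions $P/(P\pm q)^2$ decrease for $P>q$, so $P|b|^2\le\mc E(z)+o(1)$. It follows that $v\ge c$, and therefore $\eta\ge tv\ge ct$. Consequently $t\Tr H>1$ at $\eta=N^{-\delta}$, while $t\Tr H<1$ at $\eta=1$. By monotonicity there is a unique $\eta(z)$ in between with $t\Tr H=1$.

Let $b_*(z)$ be the value of $b$ at $\eta(z)$. By \eqref{eq:b} with $P=1+\tau$,
\begin{equation}\label{eq:bstar}
b_*(z)=-\frac x2+\frac{iy}{2\tau}+O_*(N^{-1/2}).
\end{equation}
At $z_0$, direct differentiation gives
\[
\partial_{\bar z}b=-a_1,\qquad\partial_{\eta^2}b=-\bar a_2,\qquad\partial_{\bar z}\Tr H=a_2,\qquad\partial_{\eta^2}\Tr H=-a_3.
\]
By the implicit function theorem, $\partial_{\bar z}b_*(z_0)=-\sigma$, and the second derivatives of $b_*$ are $O_*(1)$. Taking difference quotients in \eqref{eq:bstar} with step $N^{-1/4}$ gives
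\[
\sigma=\frac{1+\tau}{4\tau}+O_*(N^{-1/4})=\frac{1+o(1)}{Nr^2}.\qedhere
\]
\end{proof}

\end{document}
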